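# Chern–Moser theory in arbitrary codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Levi nondegenerate real hypersurface has a canonical absolute parallelism, this parallelism is a Cartan connection, and in the real-analytic case there is a convergent normal form. We determine which of these statements hold in arbitrary codimension. Finitely nondegenerate CR structures of finite type reduce to absolute parallelisms, with no uniformity assumption. Every Levi nondegenerate real-analytic CR manifold has a convergent normal form defined by linear conditions. Canonical Cartan connections, however, exist for all Levi nondegenerate manifolds of CR dimension $n$ and codimension $d$ only when $d=1$ or $d=n^2$. They fail to exist even for strongly uniform manifolds of dimension six.

## 1. Introduction

CR manifolds are smooth and integrable, but need not be embeddable. Write $n\ge1$ for the CR dimension and $d\ge1$ for the codimension. Put $N=n+d$ and $V=\mathbb C^n\times\mathbb R^d\subset\mathbb C^N$. We use two standard conditions [BER2].

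- $M$ has *type at most $\nu$* at $p$ if brackets of length at most $\nu$ of sections of $T^{1,0}\oplus T^{0,1}$ span $\mathbb CT_pM$.
- $M$ is *$\ell$-nondegenerate* at $p$ if the forms annihilating $T^{1,0}\oplus T^{0,1}$, together with their Lie derivatives of order at most $\ell$ along sections of $T^{0,1}$, span the annihilator of $T^{0,1}_p$.

Let $\mathcal C(n,d,\ell,\nu)$ be the class of manifolds satisfying both conditions everywhere. The conditions are open. Hence every finitely nondegenerate manifold of finite type lies in such a class locally, and globally if it is compact. The Levi nondegenerate manifolds form the class $\mathcal C(n,d,1,2)$, which is nonempty only for $d\le n^2$. Such a manifold is *strongly uniform* if its Levi forms at all points are equivalent.

### Parallelisms

Ezhov, Isaev and Schmalz [EIS] pose the CR equivalence problem as the problem of reduction to absolute parallelisms. Reductions are known for:

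- Levi nondegenerate hypersurfaces [Ca, Ta, CM];
- strongly uniform manifolds [Ta], with the elliptic and hyperbolic cases $n=d=2$ worked out explicitly in [EIS];
- certain generic Levi forms [Mi, GM];
- several classes of uniformly 2-nondegenerate hypersurfaces [IZ, MS, PZ, SZ].

All of these assume constancy or regularity of some pointwise algebraic invariants. For the whole class $\mathcal C(n,d,\ell,\nu)$, Kim and Zaitsev [KZ] proved that CR diffeomorphisms between two given manifolds satisfy a system $j^{r+1}f=\Phi(j^rf)$ with $r=2(d+1)\ell$. Their system depends on the pair of manifolds. They point out that no reduction to parallelisms is known when the Levi rank varies.

**Theorem A.** *Fix $n,d,\ell,\nu$ and put $r=2(d+1)\ell$. For Levi nondegenerate manifolds one may instead take $r=d+1$. Let $G$ be the group of $r$-jets of biholomorphisms of $(\mathbb C^N,0)$ whose linear part preserves $V$. Every $M\in\mathcal C(n,d,\ell,\nu)$ carries a canonical principal $G$-bundle $P(M)$ and a canonical $(V\oplus\operatorname{Lie}G)$-valued absolute parallelism $\omega$ on $P(M)$ such that:*

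1. *every local CR diffeomorphism $f$ has a natural lift $P(f)$ preserving $\omega$;*
2. *every diffeomorphism between open subsets of $P(M)$ and $P(M')$ that preserves $\omega$ is locally of the form $P(f)$.*

*The form $\omega$ depends on a jet of bounded order of the CR structure, and is real-analytic if $M$ is.*

For oriented manifolds this gives a global reduction with a single bundle, in the exact sense of [EIS]; see §3. We do not claim that $P(M)$ has minimal dimension.

### Normal forms

Let $z\in\mathbb C^n$ have weight 1 and let $w=u+iv\in\mathbb C^d$ have weight 2. Write $O(k)$ for terms of weight at least $k$. A Levi nondegenerate real-analytic germ can be written as
$$v=H(z,\bar z)+O(3),\tag{1.1}$$
where $H$ is a nondegenerate $\mathbb R^d$-valued Hermitian form. The algebra $\bigoplus\mathfrak g_\mu$ of infinitesimal automorphisms of the quadric $v=H$ is finite-dimensional [Be1]. Put $\mathfrak g_+=\bigoplus_{\mu>0}\mathfrak g_\mu$.

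Convergent normal forms are known for $d=1$ [CM], and for elliptic and hyperbolic $H$ with $n=d=2$ [Lo, ES]. In general there are formal normal forms, due to Beloshapka [Be2] and to Lamel and Stolovitch [LS]. The latter prove convergence when the formal normal form satisfies an additional identity, and they stress the problem of finding a normal form space that gives convergence. We solve this problem for every $H$.

**Theorem B.** *For every nondegenerate $H$ there is a linear space $\mathcal N_H$ of formal series, defined in §4.1, with the following properties. Let $M$ be a real-analytic germ of the form (1.1).*

1. *There are formal maps $\Psi=(z+O(2),\,w+O(3))$ such that $\Psi^{-1}(M)=\{v=H+\Phi\}$ with $\Phi\in\mathcal N_H$. They are parametrized by $\mathfrak g_+$.*
2. *All of these maps converge.*

Thus, as for hypersurfaces, the normalization is unique up to a linear automorphism of the quadric and an element of $\mathfrak g_+$.

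### Cartan connections

Canonical Cartan connections exist for $d=1$ [CM], for elliptic and hyperbolic manifolds [ČS, SS1], and for $d=n^2$ [SS2]. Question 4 of [EIS] asks whether they exist for all strongly uniform manifolds. Schmalz and Spiro [SSp] record that this is unknown already for *parabolic* manifolds, those whose Levi form is everywhere equivalent to $(|z_1|^2,\operatorname{Re}z_1\bar z_2)$.

**Theorem C.**

1. *There is a real-analytic parabolic CR structure on $\mathbb R^6$ with a CR automorphism that preserves no Cartan connection, whatever its model.*
2. *Whenever $1<d<n^2$, there is a real-analytic Levi nondegenerate manifold of CR dimension $n$ and codimension $d$ with such an automorphism.*

Together with [CM, SS2], this shows that the class $\mathcal C(n,d,1,2)$ admits canonical Cartan connections exactly when $d=1$ or $d=n^2$.

The three proofs are independent. Theorem A is proved in §§2–3, Theorem B in §4, and Theorem C in §5.

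## 2. Canonical prolongation of jets of CR coordinates

We show that an $r$-jet of CR coordinates has a canonical extension to an $(r+1)$-jet. Propagating jets along Segre chains is the method of [BER1, BER3, KZ], where it is applied to maps between two manifolds. Here we use it to construct coordinates on the space of chains of a single manifold. A least-squares condition then selects the extension. That condition needs only the injectivity of a linear map, so it remains smooth where the invariants of $M$ jump.

### 2.1. Formal coordinates and chains

Fix $p\in M$. Let $R$ be the ring of Taylor series at $p$ of smooth complex functions, and let $\mathcal O\subset R$ be the subring annihilated by $T^{0,1}$.

In suitable local coordinates $(\zeta,s)\in\mathbb C^n\times\mathbb R^d$, the bundle $T^{0,1}$ has a basis $\bar L_i\equiv\partial/\partial\bar\zeta_i$ modulo $\partial_\zeta,\partial_s$. By integrability the $\bar L_i$ commute. So the formal Cauchy problem $\bar L_if=0$, with data on $\bar\zeta=\bar\zeta(p)$, is uniquely solvable, and the coefficients of the solution depend smoothly on $p$. Hence $\mathcal O=\mathbb C[[Z]]$ for a system $Z=(z,w)$ of $N$ series vanishing at $p$.

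Call $Z$ *adapted* if $dZ(T_pM)=V$. This can be arranged by a linear change. Then $dw=d\bar w$ at $p$, and $R=\mathbb C[[z,\bar Z]]$. The relations between $Z$ and $\bar Z$ are generated by
$$w=Q(z,\bar Z),\qquad\text{or equivalently by}\qquad\bar w=\bar Q(\bar z,Z).\tag{2.1}$$
Let $P^r\to M$ be the bundle of $r$-jets of adapted systems. It is a principal $G$-bundle, with $G$ acting on the left by composition.

Put $(\mathcal O_j,Z_j)=(\mathcal O,Z)$ for even $j$ and $(\bar{\mathcal O},\bar Z)$ for odd $j$, and write $Z_j=(z_j,w_j)$. Let $A$ be a quotient of a formal power series ring over $\mathbb C$. An *$A$-point* of $\mathcal O_j$ is a local homomorphism $y:\mathcal O_j\to A$. It is specified by its coordinates $Z_j(y)\in\mathfrak m_A^N$.

Points of $\mathcal O_j$ and $\mathcal O_{j+1}$ are *incident* if they are restrictions of one homomorphism $R\to A$, that is, if they satisfy (2.1). A *chain* is a sequence $y_0,\dots,y_j$ of successively incident points of $\mathcal O_0,\dots,\mathcal O_j$. It is *based* if $y_0=0$. These notions do not depend on $Z$. By (2.1), a chain is freely specified by $y_0$ and the $z$-components of its other vertices.

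### 2.2. A parametrization of chains

Given an adapted $Z$, we construct $N$-tuples
$$F_j=(a_j,b_j)\in\mathcal O_j[[t^1,\dots,t^j]]^{n+d},$$
where each $t^i$ is a block of $n$ variables. They will vanish at the origin. At $t=0$, the tuple $F_j$ will generate $\mathcal O_j$ and satisfy $db_j=dw_j$ at $p$.

Start with $F_0=Z$. Given $F_j$, the series $a_j,Z_{j+1},t$ are coordinates on $R[[t]]$. So there is a unique expansion
$$b_j=\sum_\alpha q_\alpha\,a_j^\alpha,\qquad q_\alpha\in\mathcal O_{j+1}[[t^1,\dots,t^j]]^d.\tag{2.2}$$
At $t=0$ we have $dq_0=dw_{j+1}$ at $p$. Let $q^+$ be the column of all $q_\alpha$ with $1\le|\alpha|\le\ell$, and let $B=(\partial q^+/\partial z_{j+1})(0)$.

The matrix $B$ has rank $n$. To see this, set $t=0$. The fields $\partial/\partial a_j$ are a basis of $T^{1,0}$ or of $T^{0,1}$. The forms
$$db_j-\frac{\partial b_j}{\partial a_j}\,da_j=\sum_\alpha a_j^\alpha\,dq_\alpha$$
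are a basis of the annihilator of $T^{1,0}\oplus T^{0,1}$. Their iterated Lie derivatives at $p$ are $\alpha!\,dq_\alpha$. By $\ell$-nondegeneracy, those with $|\alpha|\le\ell$ span a space of dimension $N$, which gives the claim.

Define
$$a_{j+1}=B^*\big(q^+-q^+(0)\big)-t^{j+1},\qquad b_{j+1}=q_0.\tag{2.3}$$
Since $B^*B$ is invertible, $F_{j+1}$ has the required properties.

Let $x_j(t)$ be the unique point of $\mathcal O_j$ at which $F_j(\cdot,t)$ vanishes. By (2.2), a point $y$ is incident with $x_j(t)$ exactly when $b_{j+1}(y,t)=0$. In that case the equation $a_{j+1}(y,t)=0$ determines $t^{j+1}$. Consequently:

$(*)$ *Every based chain over $A$ equals $(x_0,x_1(t),\dots,x_j(t))$ for a unique $t\in\mathfrak m_A^{jn}$.*

**Lemma 2.1.** *If two adapted systems have the same $s\ell$-jet, they define the same points $x_j(t)$ for $j\le s$.*

*Proof.* Mark the objects of the second system with tildes. We prove by induction that
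$$\tilde F_j\equiv F_j\mod (F_j)^{(s-j)\ell+1},\tag{2.4}$$
where $(F_j)$ is the ideal generated by the components of $F_j$. This holds for $j=0$.

Assume it for some $j<s$, and put $e=(s-j)\ell\ge\ell$. In $R[[t]]$, the tuple $F_j$ generates the ideal $I=(a_j,q_0)$. Subtracting the two expansions (2.2) gives
$$\sum_\alpha(\tilde q_\alpha-q_\alpha)a_j^\alpha\in I^{e+1}.$$
Comparing coefficients of $a_j^\alpha$, we get $\tilde q_\alpha-q_\alpha\in(q_0)^{e+1-\ell}$ for $|\alpha|\le\ell$.

The exponent is positive, both $q_0$ and $\partial q_0/\partial z_{j+1}$ vanish at the origin, and the two systems have the same 1-jet. Hence $\tilde q^+(0)=q^+(0)$ and $\tilde B=B$. Now (2.3) gives (2.4) for $j+1$.

By (2.4), $\tilde F_j$ vanishes at $x_j(t)$ for $j\le s$. ∎

### 2.3. Closed chains

Put $k=d+1$. We use two published results.

- **Bloom–Graham coordinates** ([BG]; [BER2, Ch. IV]). At a point of type at most $\nu$ there are adapted coordinates and integers $2\le m_i\le\nu$ with the following property. Give $z$ weight 1 and the $i$-th component of $w$ weight $m_i$. Then the equations of $M$ are $v_i=P_i(z,\bar z,u)+(\text{weight}>m_i)$, where $P_i$ is homogeneous of weight $m_i$, and the model $v_i=P_i$ is of finite type.
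- **The Segre set criterion** ([BER1]; [BER2, §10.5]). For a real-analytic generic submanifold of finite type and codimension $d$, the endpoint map on based chains of length $d+1$ has generic rank $N$.

The first statement concerns only a finite jet, so it applies to the formal equations (2.1).

**Lemma 2.2.** *Some $N\times N$ minor $\delta(t)$ of $\partial x_k/\partial t$ vanishes to order at most $d(\nu-1)$.*

*Proof.* The least order of such a minor does not depend on the coordinates in the source or the target. By $(*)$, we may use Bloom–Graham coordinates and parametrize chains by their $z$-components.

By induction along the chain, the $i$-th $w$-component of each vertex equals that for the model, which is homogeneous of degree $m_i$, plus terms of higher degree. By the Segre set criterion, some minor for the model is nonzero. It is homogeneous of degree $\sum(m_i-1)$, and it is the leading term of the corresponding minor for $M$. ∎

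Let $A=\mathbb C[[t^1,\dots,t^k]]$. By $(*)$, the closed chain
$$x_0,\ x_1(t),\ \dots,\ x_k(t),\ \dots,\ x_1(t),\ x_0$$
has a unique parameter $\iota(t)\in\mathfrak m_A^{2kn}$. With $2kn$ new variables $s$, put
$$g(t,s)=Z\big(x_{2k}(\iota(t)+s)\big),\qquad J(t)=\partial_sg(t,0).$$
Then $g(t,0)=0$.

**Lemma 2.3.** *There is a matrix $C$ over $A$ with $JC=\delta I_N$.*

*Proof.* Fix $\xi\in\mathbb C^N$ and work over $A[\varepsilon]/(\varepsilon^2)$. Take the chain that starts at $\varepsilon\xi$ and whose other vertices have the same $z$-components as $x_1(t),\dots,x_k(t)$. It ends at $x_k(t)+\varepsilon\eta$ for some $\eta\in A^N$. Replacing $\varepsilon$ by $\varepsilon\delta$ gives a chain from $\varepsilon\delta\xi$ to $x_k(t)+\varepsilon\delta\eta$.

By Cramer's rule, $\delta\eta=(\partial x_k/\partial t)\tau$ for some vector $\tau$ over $A$. So the based chain with parameter $t+\varepsilon\tau$ has the same endpoint. Follow this based chain, and then follow the previous chain backwards.

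The result is a based chain of length $2k$ ending at $\varepsilon\delta\xi$. Modulo $\varepsilon$ it is the closed chain above, so its parameter is $\iota(t)+\varepsilon c$ for some $c$. Thus $Jc=\delta\xi$. ∎

### 2.4. The normalization

**Proposition 2.4.** *For $r$ as in Theorem A there is a smooth section $\sigma:P^r\to P^{r+1}$ that commutes with all local CR diffeomorphisms.*

*Proof.* First let $r=2k\ell$, and put $e=(r+1)d(\nu-1)$. For $f\in\mathbb C[[t,s]]^N$, let $[f]$ be its part of degree exactly $r+1$ in $s$ and at most $e$ in $t$. Give all spaces of polynomials the Hermitian product in which the monomials are orthonormal. For homogeneous polynomial maps $h:\mathbb C^N\to\mathbb C^N$ of degree $r+1$, define
$$Th=[\,h(J(t)s)\,].$$
The map $T$ is injective. Indeed, if $Th=0$, then $h(J(t)s)\equiv0$ modulo $(t)^{e+1}$. Substituting $s=C(t)\xi$ gives $\delta^{r+1}h(\xi)\equiv0$ modulo $(t)^{e+1}$. Hence $h=0$ by Lemma 2.2.

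Call $Z$ *normal* if $T^*[g]=0$. Any adapted system with the same $r$-jet as $Z$ has the form $\tilde Z=\Psi(Z)$, where $\Psi=\mathrm{id}+h+(\text{degree}>r+1)$. By Lemma 2.1, the two systems have the same points $x_0,\dots,x_{2k}$, and hence the same $\iota$. So $\tilde g=\Psi\circ g$. Since $g(t,0)=0$, this gives
$$\tilde J=J,\qquad[\tilde g]=[g]+Th.$$
Thus $\tilde Z$ is normal exactly when
$$h=-(T^*T)^{-1}T^*[g].\tag{2.5}$$
Each $r$-jet therefore extends to a unique $(r+1)$-jet of a normal system. This defines $\sigma$, using only the CR structure.

The right side of (2.5) is obtained from a bounded number of coefficients of $Q$ by conjugation and by rational operations with nonvanishing denominators. Hence $\sigma$ is smooth, and it is real-analytic if $M$ is.

Now let $M$ be Levi nondegenerate and $r=k$. Let $y(t)$ be the coordinate vector of $x_k(t)$, with its coefficients conjugated if $k$ is odd. If $\tilde Z=\Psi(Z)$ has the same $r$-jet as $Z$, then $\tilde y=\Psi\circ y$ by Lemma 2.1.

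The $w$-part of $y$ has no linear terms. Let $y^0$ consist of the linear terms of the $z$-part and the quadratic terms of the $w$-part. By Lemma 2.2 with $\nu=2$, the map $y^0$ has generic rank $N$. So $h\mapsto h\circ y^0$ is injective on polynomials.

Give $z,w$ weights $1,2$. Let $W_\mu$ be the space of $\mathbb C^N$-valued polynomials all of whose monomials have weight $\mu$ and degree greater than $r$. If $\Psi=\mathrm{id}+h+(\text{weight}>\mu)$ with $h\in W_\mu$ and $\mu>r$, then
$$\tilde y=y+h\circ y^0+(\text{degree}>\mu),\qquad\tilde y^0=y^0.$$
Call $Z$ normal if the degree $\mu$ part of $y$ is orthogonal to $W_\mu\circ y^0$ for $r<\mu\le2r+2$. Successive corrections of the form (2.5) produce a normal system. It is unique through weight $2r+2$, hence through degree $r+1$. This defines $\sigma$, and smoothness follows as before. ∎

## 3. Proof of Theorem A

Let $P(M)=P^r$, with projection $\pi$. We pull back the tautological form of $P^{r+1}$ by $\sigma$, as follows.

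Represent $\xi\in T_eP^r$ by a smooth curve $(p_\tau,Z_\tau)$ of adapted formal systems with $j^{r+1}Z_0=\sigma(e)$. In local coordinates $x$ on $M$, write
$$Z_\tau=\sum_\beta c_\beta(\tau)\,(x-x(p_\tau))^\beta.$$
Let $\dot Z$ be the termwise derivative at $\tau=0$, with $x$ fixed. This differentiation commutes with the $\bar L_i$, so $\dot Z\in\mathcal O^N$. Write
$$\dot Z=\sum_{j\ge0}\Theta_j(Z_0),$$
with $\Theta_j$ homogeneous of degree $j$. For $j\le r$, the term $\Theta_j$ depends only on $\xi$ and $j^{j+1}Z_0$, and it is linear in $\xi$. So $\Theta_0,\dots,\Theta_r$ are smooth 1-forms on $P^r$, and only the last involves $\sigma$. Note that $\Theta_0=-dZ_0\circ\pi_*$ takes values in $V$.

We have $\mathfrak{gl}_N(\mathbb C)=\mathfrak a\oplus\mathfrak c$, where
$$\mathfrak a=\left\{\begin{pmatrix}A&B\\0&D\end{pmatrix}:D\text{ real}\right\},\qquad
\mathfrak c=\left\{\begin{pmatrix}0&0\\C&iD\end{pmatrix}:D\text{ real}\right\}.$$
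Here $\mathfrak a$ is the stabilizer of $V$. Define
$$\omega=(-\Theta_0,\ \mathrm{pr}_{\mathfrak a}\Theta_1,\ \Theta_2,\dots,\Theta_r).$$
The vertical field generated by $Y\in\operatorname{Lie}G$ has $\omega=(0,Y)$, and $\Theta_0$ induces an isomorphism $T_pM\to V$. Thus $\omega$ is a parallelism. It is preserved by the lifts $P(f):j^rZ\mapsto j^r(Z\circ f^{-1})$, because these commute with $\sigma$. This proves (1).

For (2), let $\Phi$ preserve $\omega$. It preserves the vertical distribution $\ker\Theta_0$, so it locally covers a map $f$. If $\Phi(j^rZ)=j^rZ'$, then $dZ'\circ df=dZ$. Hence $f$ is a local CR diffeomorphism.

After composing with $P(f)^{-1}$, we may assume that $\Phi$ fixes base points and 1-jets. It preserves the fundamental vector fields, so it commutes locally with $G$. Suppose inductively that, for some $2\le j\le r$,
$$\Phi(j^rZ)=j^r\big(Z+h_Z(Z)+(\text{degree}>j)\big),$$
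with $h_Z$ homogeneous of degree $j$. Differentiating along a curve and taking terms of degree $j-1$ gives
$$\Phi^*\Theta_{j-1}=\Theta_{j-1}+\partial_{\Theta_0}h_Z,$$
where $\partial_v$ denotes the directional derivative. If $j\ge3$, then $\partial_vh_Z=0$ for all $v\in V$. Since $V$ spans $\mathbb C^N$ over $\mathbb C$, we get $h_Z=0$.

If $j=2$, we get $L=\partial_vh_Z\in\mathfrak c$ for all $Z$ and all $v\in V$. For linear $a\in G$ near the identity we have $h_{aZ}=a\circ h_Z\circ a^{-1}$, so $aLa^{-1}\in\mathfrak c$ as well. Hence $[Y,L]\in\mathfrak c$ for all $Y\in\mathfrak a$. Take
$$Y=\begin{pmatrix}0&B\\0&0\end{pmatrix},\qquad L=\begin{pmatrix}0&0\\C&iD\end{pmatrix}.$$
The top row of $[Y,L]$ is $(BC,\,iBD)$. It vanishes for all $B$, so $L=0$, and again $h_Z=0$. By induction $\Phi$ is the identity. ∎

**Global form.** If $M$ is oriented, restrict to the jets for which $dZ$ preserves orientation. The structure group is then connected, so a diffeomorphism preserving $\omega$ maps fibres to fibres. Thus $f\mapsto P(f)$ is a bijection between orientation-preserving CR diffeomorphisms and isomorphisms of the parallelisms.

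**Neither hypothesis can be dropped.** The manifold $S^3\times\mathbb R$ is 1-nondegenerate but has an infinite-dimensional automorphism group. The hypersurface $v=|z|^4$ of [KZ, Example 1.2] has finite type. Away from $z=0$ it has the infinitesimal automorphism $(2z)^{-1}\partial_z+2iz^2\partial_w$, which is unbounded as $z\to0$. A vector field preserving a smooth parallelism satisfies a linear ODE along every curve, so it cannot blow up in this way.

## 4. Proof of Theorem B

We first reduce the problem to finitely many unknown functions of $u$. We then impose a linear condition whose linearization is a polynomial in the Euler operator $u\cdot\partial_u$. Its inverse gains as many derivatives as the nonlinear terms use.

The first step follows [CM] and is close to [LS, Theorem 2]. Gaining derivatives in this way is the "big denominators" idea of [St, LS]. The new ingredients are the operator (4.3) and the derivative count in Lemma 4.4.

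### 4.1. The space $\mathcal N_H$

A pair $X=(f,g)$ of holomorphic polynomials, with values in $\mathbb C^n\times\mathbb C^d$, has *degree* $\mu$ if $f$ has weight $\mu+1$ and $g$ has weight $\mu+2$. Put
$$L_HX=\big(2\operatorname{Re}H(f,\bar z)-\operatorname{Im}g\big)\big|_{w=u+iH(z,\bar z)}.$$
The kernel of $L_H$ in degree $\mu$ is $\mathfrak g_\mu$.

Let $M=\{v=\varphi\}$ with $\varphi=H+O(3)$. Let $\Psi=\mathrm{id}+X+(\text{higher degree})$, where $X$ has degree $\mu\ge1$. Substitution gives the usual rule
$$\Psi^{-1}(M)=\{v=\varphi+L_HX+O(\mu+3)\}.\tag{4.1}$$

By nondegeneracy, $a\mapsto H(a,\cdot)$ has a complex linear left inverse $\Pi$. Write $\varphi_{kl}$ for the part of $\varphi$ of bidegree $(k,l)$ in $(z,\bar z)$. Call a real series $\varphi$ *weakly normal* if
$$\varphi_{k0}=0\quad(k\ge0),\qquad\Pi\,\varphi_{k1}(z,\cdot,u)=0\quad(k\ge2).\tag{4.2}$$
Let $\mathcal W_\mu$ be the space of weakly normal polynomials of weight $\mu+2$.

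The *data* of a pair $(f,g)$ are the following functions of $u\in\mathbb R^d$:
$$(q,p,A)=\big(\operatorname{Re}g(0,u),\ f(0,u),\ f_z(0,u)\big).$$
Any data are realized by the pair $(p(w)+A(w)z,\ q(w))$. Let $\mathcal D_\mu$ be the space of data of pairs of degree $\mu$. Then $\mathcal D_{2j}\oplus\mathcal D_{2j+1}$ consists of the triples $(q,p,A)$ that are homogeneous in $u$ of degrees $(j+1,j+1,j)$.

**Lemma 4.1.** *Let $H'$ be close to $H$. For each real polynomial $\psi$ there is a unique $X$ with zero data such that $\psi+L_{H'}X$ is weakly normal.*

*Proof.* Zero data means that $f$ is at least quadratic in $z$ and that $\operatorname{Re}g(0,u)=0$. The first condition in (4.2) reads
$$g(z,u)-\bar g(0,u)=2i\,\psi(z,0,u),$$
which determines $g$. The contribution of $f$ to the terms linear in $\bar z$ is $H'(f(z,u),\bar z)$. Since $a\mapsto\Pi H'(a,\cdot)$ is invertible, the second condition determines $f$. ∎

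It follows that for polynomial data $D$ there is a unique $X_D$ with data $D$ such that $\mathcal LD:=L_HX_D$ is weakly normal. The operator $\mathcal L$ commutes with translations in $u$. It maps $\mathcal D_\mu$ onto $\mathcal W_\mu\cap\operatorname{im}L_H$, with kernel isomorphic to $\mathfrak g_\mu$.

Fix $m\ge1$ such that $\mathfrak g_\mu=0$ for all $\mu\ge2m$. For $\mu=2m$ and $\mu=2m+1$, choose a left inverse $\Lambda:\mathcal W_\mu\to\mathcal D_\mu$ of $\mathcal L$. Set $\Lambda=0$ on all other $\mathcal W_\mu$.

For weakly normal $\varphi$, let $\varphi^u=\varphi(z,\bar z,u+u')$, regarded as a series in $(z,\bar z,u')$. Then $\Lambda\varphi^u$ is a triple of polynomials in $u'$. Define
$$(\mathcal R\varphi)(u)=(\Lambda\varphi^u)\big|_{u'=u}.\tag{4.3}$$
This is a linear differential operator with polynomial coefficients, acting on the $\varphi_{kl}$ with $k+l\le2m+3$. Counting weights shows that it maps $\mathcal W_\mu$ to $\mathcal D_\mu$, and that it vanishes on $\mathcal W_\mu$ for $\mu<2m$.

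Since $\mathcal L$ commutes with translations, $\Lambda(\mathcal LD)^u$ is the component of $D(u+u')$ in $\mathcal D_{2m}\oplus\mathcal D_{2m+1}$. If $P$ is homogeneous of degree $i$, the part of $P(u+u')$ of degree $e$ in $u'$ equals $\binom ieP(u)$ at $u'=u$. Therefore, with $E=u\cdot\partial_u$,
$$\mathcal R\mathcal L(q,p,A)=\mathcal S(q,p,A):=\left(\binom E{m+1}q,\ \binom E{m+1}p,\ \binom EmA\right).\tag{4.4}$$
The operator $\mathcal S$ is invertible on $\mathcal D_\mu$ for every $\mu\ge2m$.

**Definition.** For $1\le\mu<2m$, let $\mathcal N_\mu$ be any complement of $\mathcal L\mathcal D_\mu$ in $\mathcal W_\mu$. For $\mu\ge2m$, let $\mathcal N_\mu=\mathcal W_\mu\cap\ker\mathcal R$. Put $\mathcal N_H=\prod_{\mu\ge1}\mathcal N_\mu$.

So $\mathcal N_H$ is defined by (4.2), the equation $\mathcal R\Phi=0$, and finitely many linear conditions on coefficients of low weight.

By Lemma 4.1 and (4.4), $\mathcal N_\mu$ is a complement of the image of $L_H$ in weight $\mu+2$. Every map $\Psi=(z+O(2),\,w+O(3))$ factors uniquely as $(\mathrm{id}+X_1)\circ(\mathrm{id}+X_2)\circ\cdots$, with $X_\mu$ of degree $\mu$. By (4.1), once the earlier factors are chosen, the $X_\mu$ that normalize weight $\mu+2$ form an affine space over $\mathfrak g_\mu$. This proves part (1).

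### 4.2. Weak normalization with prescribed data

Let $M=\{v=\varphi\}$ be real-analytic. Put
$$\varphi_\epsilon=\epsilon^{-2}\varphi(\epsilon z,\epsilon\bar z,\epsilon^2u),\qquad M_\epsilon=\{v=\varphi_\epsilon\}.$$
This family is analytic in $\epsilon$, and $M_0$ is the quadric. For data $D$, let $j_uD$ consist of the $(m+1)$-jets at $u$ of the first two components and the $m$-jet of the third.

**Lemma 4.2.** *Let $D$ be a germ of analytic data at $u_0$, with $(\epsilon,u_0,j_{u_0}D)$ small. There is a unique biholomorphic germ $F$ at $(0,u_0)$ such that $F-\mathrm{id}$ has data $D$ and $F^{-1}(M_\epsilon)$ has a weakly normal equation $v=\varphi_{\epsilon,D}$. It depends analytically on parameters.*

*Proof.* Let $(q,p,A)=(u,0,I)+D$, and write $M_\epsilon$ as $w=Q(z,\bar z,\bar w)$. The point $F(0,u)$ must lie on $M_\epsilon$, so it equals
$$\gamma(u)=\big(p,\ q+i\varphi_\epsilon(p,\bar p,q)\big).$$
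The first condition in (4.2) says that the complexification of $F^{-1}(M_\epsilon)$ contains $\{\bar z=0,\ \bar w=w\}$. So the maps with the given data that satisfy it are exactly
$$F=\big(f,\ Q(f,\bar\gamma(w))\big),\qquad f=p(w)+A(w)K(z,w),\tag{4.5}$$
where $K-z$ is at least quadratic in $z$. These maps are invertible, since their differentials are close to the identity.

Let $v=\psi$ be the equation obtained for $K=z$. For general $K$, the part of the equation linear in $\bar z$ is $\psi_{\bar z}(K(z,u),0,u)\bar z$. Put $\beta(z,u)=\Pi\psi_{\bar z}(z,0,u)$. The second condition in (4.2) becomes
$$\beta(K(z,u),u)=\beta_z(0,u)\,z.$$
The Levi form of $\psi$ is close to $H$, so $\beta_z(0,u)$ is invertible. The analytic implicit function theorem gives a unique $K$. ∎

**Lemma 4.3.** *Let $\mu\ge1$. For $i=1,2$, let $\psi_i=H_i+O(3)$ be weakly normal through weight $\mu+1$, with $H_1$ close to $H$. Let $\Psi$ fix $0$ and map $\{v=\psi_2\}$ to $\{v=\psi_1\}$. Suppose the data of $\Psi-\mathrm{id}$ have degree at least $\mu$. Then $\Psi-\mathrm{id}$ has degree at least $\mu$, and $\psi_1=\psi_2$ through weight $\mu+1$.*

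*Proof.* Comparing terms of weight at most 2 gives $\Psi=(Az+O(2),\,Bw+O(3))$ with $B$ real. The hypothesis on the data gives $A=I$ and $B=I$.

Suppose the lowest term $X$ of $\Psi-\mathrm{id}$ has degree less than $\mu$. Then $X$ has zero data, and $L_{H_1}X$ is weakly normal by (4.1). Lemma 4.1 gives $X=0$, a contradiction. The last assertion follows from (4.1). ∎

**Lemma 4.4.** *There is a real-analytic germ $\Gamma$ at the origin, with values in $\mathcal D_{2m}\oplus\mathcal D_{2m+1}$, such that*
$$\Lambda(\varphi_{\epsilon,D})^u=\Gamma(\epsilon,u,j_uD).$$
*Moreover $\Gamma(0,u,0)=0$, and the differential of $\Gamma$ in the last variable at $(0,u,0)$ sends $j_uD$ to $\Lambda(\mathcal LD)^u$.*

*Proof.* Suppose $j_{u_0}D=j_{u_0}\tilde D$, and let $F,\tilde F$ be the corresponding maps. By (4.5), $F(0,u)$ is a function of $(q(u),p(u))$, and $F_z(0,u)$ is a function of $(q(u),p(u),A(u))$. So $F(0,u)$ and $\tilde F(0,u)$ have the same $(m+1)$-jet at $u_0$, while $F_z(0,u)$ and $\tilde F_z(0,u)$ have the same $m$-jet.

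Move $u_0$ to the origin. By the chain rule, the data of $F^{-1}\tilde F-\mathrm{id}$ vanish to orders $(m+2,m+2,m+1)$. That is, they have degree at least $2m+2$. By Lemma 4.3, the two defining functions agree through weight $2m+3$. Hence $\Lambda$ takes the same value on both.

We may therefore replace $D$ by its Taylor polynomial, and Lemma 4.2 shows that $\Gamma$ is analytic.

For $\epsilon=0$ and $D=0$ we have $F=\mathrm{id}$, so $\Gamma(0,u,0)=0$. Now keep $\epsilon=0$ and differentiate the maps corresponding to $tD$ at $t=0$. We obtain a pair $X$ with data $D$ such that $\partial_t\varphi_{0,tD}|_{t=0}=L_HX$ is weakly normal. Thus $L_HX=\mathcal LD$. ∎

It matters here that $q$ and $p$ carry the same number of derivatives, because they mix when the base point moves. This is why we use the degrees $2m,2m+1$ and not $2m-1,2m$.

### 4.3. Convergence

Let $\hat\Psi$ be a formal normalization of $M$. After pulling $M$ back by a polynomial truncation of $\hat\Psi$, we may assume that $\hat\Psi-\mathrm{id}$ has degree at least $2m$. Then $M$ is already normal through weight $2m+1$. Since $\mathfrak g_\mu=0$ for $\mu\ge2m$, the map $\hat\Psi$ is the only normalization of this form.

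It thus suffices to construct a convergent normalization of this form. All the conditions are homogeneous, so we may replace $M$ by $M_\epsilon$ for any $\epsilon>0$.

Fix $\rho>0$ smaller than a radius of convergence of $\Gamma$. We use the Banach algebra norm
$$\Big\|\sum c_\alpha u^\alpha\Big\|=\sum|c_\alpha|\rho^{|\alpha|}.$$
Let $\mathcal B'$ be the space of data of finite norm that vanish at $0$ to orders $(m+1,m+1,m)$. Let $\mathcal B=\mathcal S^{-1}\mathcal B'$ within the data vanishing to these orders, with norm $\|\mathcal SD\|$. Then $\mathcal S:\mathcal B\to\mathcal B'$ is an isomorphism of real Banach spaces.

For fixed $e$ there is a constant $c$ with $i^e\le c\binom ie$ for all $i\ge e$. So by (4.4), each component of $u\mapsto j_uD$ has norm at most a constant times $\|\mathcal SD\|$. Substitution of small elements of a Banach algebra into a convergent series is analytic. Hence
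$$\mathcal F(\epsilon,D)(u)=\Gamma(\epsilon,u,j_uD)\big|_{u'=u}$$
defines an analytic map from a neighbourhood of $0$ in $\mathbb R\times\mathcal B$ to $\mathcal B'$. The required vanishing orders hold because the values of $\Gamma$ are homogeneous in $u'$ of degrees $(m+1,m+1,m)$.

By Lemma 4.4 and (4.4),
$$\mathcal F(\epsilon,D)=\mathcal R\varphi_{\epsilon,D},\qquad\mathcal F(0,0)=0,\qquad\partial_D\mathcal F(0,0)=\mathcal S.$$
For small $\epsilon>0$, the implicit function theorem gives a small $D\in\mathcal B$ with $\mathcal R\varphi_{\epsilon,D}=0$.

Let $F$ be the corresponding holomorphic map from Lemma 4.2. By Lemma 4.3 with $\mu=2m$, the map $F-\mathrm{id}$ has degree at least $2m$, and the equation is unchanged through weight $2m+1$. So $\varphi_{\epsilon,D}-H\in\mathcal N_H$, and $F$ is the required convergent normalization. ∎

## 5. Proof of Theorem C

We use the term *Cartan connection* in a broad sense. It consists of a principal bundle $\mathcal P\to M$ with any Lie structure group $B$, a finite-dimensional representation $\rho$ of $B$ on a space $\mathfrak e\supset\operatorname{Lie}B$, and an $\mathfrak e$-valued parallelism $\omega$. We require that $R_b^*\omega=\rho(b)^{-1}\omega$ and that $\omega$ reproduce the generators of the fundamental vector fields. No Lie bracket on $\mathfrak e$ is needed.

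A diffeomorphism of $M$ *preserves* the connection if it is covered by a diffeomorphism of $\mathcal P$ that preserves $\omega$.

### 5.1. The obstruction

**Lemma 5.1.** *Suppose $f$ preserves a Cartan connection and fixes each point of a smooth curve $c(\tau)$. Then the eigenvalues of $df_{c(\tau)}$ lie in a finite set independent of $\tau$.*

*Proof.* For $e\in\mathcal P$ and $Y,Y'\in\mathfrak e$, put $K_e(Y,Y')=\omega_e([\omega^{-1}Y,\omega^{-1}Y'])$. The function $K$ is $B$-equivariant and is invariant under the lift $\tilde f$. Differentiating the equivariance of $\omega$ gives $K_e(X,\cdot)=\rho_*(X)$ for $X\in\operatorname{Lie}B$.

Lift $c$ to a curve $e(\tau)$ and write $\tilde f(e(\tau))=e(\tau)b(\tau)$. Put
$$A=\rho(b),\qquad Y=\omega(\dot e),\qquad L=K_e(Y,\cdot).$$
Since $K_{eb}=K_e$, the map $A$ is an automorphism of $K_e$. Since $\tilde f$ preserves $\omega$, we have $Y=A^{-1}Y+b^{-1}\dot b$. Therefore
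$$A^{-1}\dot A=K_e(Y-A^{-1}Y,\cdot)=L-A^{-1}LA.$$
Thus $\dot A=[A,L]$, and the spectrum of $A$ is constant. Finally, $\omega$ identifies $df_{c(\tau)}$ with the map induced by $A(\tau)$ on $\mathfrak e/\operatorname{Lie}B$. ∎

### 5.2. Automorphisms with varying eigenvalues

Let $n\ge2$, and let $U$ be the linear map of $\mathbb C^n$ that replaces $\zeta_2$ by $\zeta_2+\zeta_1$. Suppose we are given:

- a nondegenerate $\mathbb R^d$-valued Hermitian form $H$, and $S\in GL_d(\mathbb R)$ with $H(U\zeta)=SH(\zeta)$;
- a row vector $\lambda$, and $u_0\in\mathbb R^d$ with $Su_0=u_0$ and $\lambda u_0\ne0$;
- a real-analytic real function $\kappa$ on $\mathbb C^n$ with
$$\kappa(0)=0,\qquad\kappa(e^{i\theta}\zeta)=\kappa(\zeta),\qquad\kappa(U\zeta)=\kappa(\zeta)+\lambda H(\zeta).$$

Define $\chi:\mathbb C^n\times\mathbb R^d\to\mathbb C^N$ and a diffeomorphism $f$ of $\mathbb C^n\times\mathbb R^d$ by
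$$\chi(\zeta,u)=\big(e^{-\kappa(\zeta)}\zeta,\ u+iH(\zeta)\big),\qquad f(\zeta,u)=\big(e^{i\lambda u}U\zeta,\ Su\big).$$
The hypotheses give $\chi\circ f=\Psi\circ\chi$, where $\Psi$ is the biholomorphism
$$\Psi(z,w)=(e^{i\lambda w}Uz,\ Sw).$$

Let $M$ be the open set on which $\chi$ is a generic immersion with nondegenerate Levi form, with the induced CR structure. It is $f$-invariant, and $f$ is a CR automorphism of it. It contains $\{\zeta=0\}$, since near that set the image is $v=H(z)$ up to terms of order four in $z$.

The map $f$ fixes the points $(0,\tau u_0)$, and there its differential has the eigenvalue $e^{i\tau\lambda u_0}$. By Lemma 5.1, $f$ preserves no Cartan connection, even near the origin.

### 5.3. Proof of part (2)

The operator $\Delta=U^*-1$ on real Hermitian forms is nilpotent. It suffices to find a $\Delta$-invariant space $W$ of forms, of dimension $d$ and with no common kernel, and a Hermitian form $\kappa$ such that
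$$\Delta\kappa\in W\setminus\Delta W.$$
Indeed, let the components of $H$ be a basis of $W$, and write $\Delta\kappa=\lambda H$. Then $\lambda$ is not in the row space of $S-I$, so a suitable $u_0$ exists.

Use the standard basis $|\zeta_i|^2,\ \operatorname{Re}\zeta_i\bar\zeta_j,\ \operatorname{Im}\zeta_i\bar\zeta_j$ $(i>j)$. Let $W_2$ be spanned by all basis forms except $|\zeta_2|^2$. Let $W_1$ be spanned by all except $|\zeta_2|^2$ and $\operatorname{Re}\zeta_2\bar\zeta_1$. Let
$$W_0=\Big\langle\,|\zeta_1|^2,\ \operatorname{Im}\zeta_2\bar\zeta_1+\sum_{j\ge3}|\zeta_j|^2\Big\rangle.$$
The spaces $W_0\subset W_1\subset W_2$ are $\Delta$-invariant, and $W_0$ contains a nondegenerate form.

For $2\le d\le n^2-2$, nilpotence gives an invariant space $W$ of dimension $d$ with $W_0\subset W\subset W_1$. Take $\kappa=\operatorname{Re}\zeta_2\bar\zeta_1$. Then $\Delta\kappa=|\zeta_1|^2\in W$. This form is not in $\Delta W_1$, which is spanned by the real and imaginary parts of $\zeta_1\bar\zeta_j$ for $j\ge3$.

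For $d=n^2-1$, take $W=W_2$ and $\kappa=|\zeta_2|^2$. Then $\Delta\kappa=2\operatorname{Re}\zeta_2\bar\zeta_1+|\zeta_1|^2\in W$, while no element of $\Delta W$ involves $\operatorname{Re}\zeta_2\bar\zeta_1$. ∎

### 5.4. Proof of part (1)

Take $n=d=2$, $S=I$, $\lambda=(1,0)$, and
$$H=\big(|\zeta_1|^2,\ \operatorname{Im}\zeta_2\bar\zeta_1\big),\qquad\kappa=\operatorname{Re}\zeta_2\bar\zeta_1+\phi(\operatorname{Im}\zeta_2\bar\zeta_1).$$
Here $\phi$ is the real-analytic function on $\mathbb R$ defined by
$$\phi(0)=\phi'(0)=0,\qquad\phi''(x)=\frac4{1+\sqrt{1+16x^2}}.$$
The hypotheses of §5.2 hold. It remains to show that $\chi$ is everywhere a generic immersion with parabolic Levi form. We use the fact that the Levi form of a rigid manifold $v=F(z,\bar z)$ is the complex Hessian of $F$.

*Points with $\zeta_1=0$.* Here $\kappa=0$ and $d\kappa=\operatorname{Re}(\zeta_2\,d\bar\zeta_1)$. So $\zeta\mapsto z=e^{-\kappa}\zeta$ has an invertible triangular differential. The image is locally $v=e^{2\kappa}H(z)$, where $\kappa$ vanishes on $z_1=0$. At $z_1=0$ the two Hessians are
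$$|dz_1|^2\qquad\text{and}\qquad\operatorname{Im}(dz_2\,d\bar z_1)+c_0|dz_1|^2$$
for some real $c_0$. This pair is parabolic.

*Points with $\zeta_1\neq0$.* Use the local holomorphic coordinates $w_1,\ s=z_2/z_1,\ w_2,\ \log z_1$. Since $v_1=|\zeta_1|^2$ and $s=\zeta_2/\zeta_1$, the map $\chi$ is a local diffeomorphism onto the rigid manifold
$$v_2=x,\qquad-\log|z_1|=\psi,$$
where
$$x=v_1\operatorname{Im}s,\qquad\psi=-\tfrac12\log v_1+v_1\operatorname{Re}s+\phi(x).$$
Use the coframe $\alpha=v_1^{-1}\partial v_1$, $\beta=v_1\,\partial\operatorname{Im}s$. Then $\partial x=x\alpha+\beta$ and $v_1\,\partial\operatorname{Re}s=i\beta$. With $c=\phi''(x)$, we obtain
$$\operatorname{Hess}x=2\operatorname{Re}\alpha\bar\beta,$$
$$\operatorname{Hess}\psi=\tfrac12|\alpha|^2+2\operatorname{Im}\alpha\bar\beta+c\,|x\alpha+\beta|^2+\phi'(x)\operatorname{Hess}x.$$
The choice of $\phi$ gives $\tfrac12+cx^2=1/c$. Hence, modulo a real multiple of $\operatorname{Hess}x$,
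$$\operatorname{Hess}\psi\equiv c^{-1}|\alpha|^2+2\operatorname{Im}\alpha\bar\beta+c|\beta|^2=c^{-1}|\gamma|^2,\qquad\gamma=\alpha+ic\beta.$$
Also $\operatorname{Hess}x=2\operatorname{Re}\gamma\bar\beta$. The Levi form is therefore equivalent to $(|\gamma|^2,\operatorname{Re}\gamma\bar\beta)$, which is parabolic.

So $M=\mathbb C^2\times\mathbb R^2$ is a parabolic CR manifold, and its automorphism
$$(\zeta_1,\zeta_2,u)\mapsto\big(e^{iu_1}\zeta_1,\ e^{iu_1}(\zeta_2+\zeta_1),\ u\big)$$
preserves no Cartan connection. ∎

Taking products with quadrics gives strongly uniform examples in every codimension $d\ge2$.
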